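\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
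\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\law}{law}

\begin{document}

\title{Weak well-posedness and Sinai localization for\\ Langevin dynamics in a continuous potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the kinetic Langevin equation on the line with a potential $U$ that is only continuous. The force $-U'$ is then a distribution of regularity $-1$, while the scaling-critical regularity is $-\frac13$. Assuming only that $U(x)\geqslant -K(1+x^2)$, we prove existence and uniqueness in law of energy solutions. We also show that the law depends continuously on $U$ in the locally uniform topology, for every starting point with nonzero velocity. In particular, this constructs the motion of a massive Brownian particle in a white noise force field. That process converges to Brox's diffusion as the friction tends to infinity, and at every fixed friction it obeys Sinai's $(\log t)^2$ law.
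\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the Langevin equation
\begin{equation}\label{SDE}
 \dd X_t=V_t\,\dd t,\qquad \dd V_t=-U'(X_t)\,\dd t-\gamma V_t\,\dd t+\sqrt{2\gamma}\,\dd B_t,\qquad (X_0,V_0)\sim\nu,
\end{equation}
for $Z=(X,V)$ in $\R^2$, where $\gamma>0$ and $U:\R\to\R$ is continuous. The main example is a two-sided Brownian motion $U$, so that the force is spatial white noise. If inertia is neglected, this is the model of Brox \cite{Bro86}, the continuum version of Sinai's walk \cite{Sin82}. Brox's diffusion can be constructed by a scale function and a time change, and the same works for any continuous potential. With inertia, the state space is two-dimensional, the noise is degenerate and the dynamics is not reversible, so that construction is not available. As far as we know, it has been open whether \eqref{SDE} can be solved for a Brownian potential at all.

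The obstacle can be read off from scaling. The map $(t,x,v)\mapsto(\varepsilon^2t,\varepsilon^3x,\varepsilon v)$ preserves the law of Brownian motion and its integral, and it replaces a force $F$ by $\varepsilon F(\varepsilon^3\cdot)$. A force of H\"older--Besov regularity $\beta$ is therefore multiplied by $\varepsilon^{1+3\beta}$, and the equation is \emph{supercritical} if
\begin{equation}\label{crit}
 \beta<-\tfrac13 .
\end{equation}
White noise has regularity just below $-\frac12$, and for the derivative of a general continuous function we only have $\beta=-1$.

Kinetic equations with irregular drift have received much attention. For drifts that are functions we refer to \cite{CdR17,FFPV17,RYZ26}, and for constructions and ergodicity with singular potentials to \cite{CG10,CGP26}. Distributional drifts are usually measured in anisotropic spaces, in which one derivative in $x$ counts as three derivatives in $v$. Translated to forces depending only on $x$, the Young regime of \cite{IPRT24} is $\beta>-\frac16$. The paracontrolled theory of Hao, Zhang, Zhu and Zhu \cite{HZZZ24} reaches $\beta>-\frac29$ for drifts that can be enhanced, and a condition on the divergence in $v$ gives access to the subcritical range \cite{CHZ25}. All these results on distributional drifts stop before \eqref{crit}. Supercritical distributional drifts have been treated for SDEs with non-degenerate noise \cite{HZ23,GP24}.

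We work with a version of the \emph{energy solutions} of \cite{GJ14,GJ13,GP24}. Let
\[
 H(x,v)=\tfrac12v^2+U(x),\qquad E_t=H(X_t,V_t).
\]
For smooth $U$, It\^o's formula gives
\begin{equation}\label{balance}
 \dd X_t=V_t\,\dd t,\qquad \dd E_t=\gamma(1-V_t^2)\,\dd t+\sqrt{2\gamma}\,V_t\,\dd B_t .
\end{equation}
No derivative of $U$ appears here, but the sign of $V$ is no longer determined. An energy solution is a continuous solution of \eqref{balance} that satisfies a bound on its marginals and a bound on its additive functionals, see Definition~\ref{def}.

Our results are as follows. For $K>0$ let $\cU_K$ be the set of continuous $U$ with $U(x)\geqslant-K(1+x^2)$. The lower bound serves only to exclude explosion.

\begin{theorem}\label{main}
Let $\gamma>0$ and $U\in\cU_K$.
\begin{enumerate}[i.]
\item For every probability measure $\nu\ll\Leb$ on $\R^2$ there is an energy solution to \eqref{SDE}. It is unique in law and it is a Markov process. For smooth $U$ it is the classical solution.
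\item Its law is $\int\PP^U_z\,\nu(\dd z)$, where $z\mapsto\PP_z^U$ is a weakly continuous family of probability measures on $C(\R_+;\R^2)$, indexed by the points $z=(x,v)$ with $v\neq0$. If $U_n\in\cU_K$ converges locally uniformly to $U$, then $\PP_z^{U_n}\to\PP_z^U$ weakly for every such $z$.
\end{enumerate}
\end{theorem}

Thus no renormalization or enhancement of $U$ is needed, and the limit does not depend on how $U$ is smoothed.

The uniqueness proof is carried out in the variables $(x,E)$, whose use goes back to Kramers \cite{Kra40}. The phase space becomes two copies of the epigraph of $U$, glued along the rough graph, and the Hamiltonian vector field becomes $v\partial_x$. Translations in $E$ commute with $\partial_x$, but they do not respect the gluing. We therefore regularize the even part in $v$ of a function by averaging over higher energies, and the odd part by averaging over lower energies. Each operation preserves the relevant boundary condition. Since they are adjoint to each other, the singular terms cancel exactly, whatever the modulus of continuity of $U$.

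\begin{remark}\label{rem}
\begin{enumerate}[i.]
\item Equation \eqref{balance} and the bound on the marginals alone do not imply uniqueness. If $U=0$ and $V_0>0$, then $(X_0+\int_0^\cdot|V_s|\,\dd s,|V|)$ satisfies both, with the Brownian motion $\int\sgn(V)\,\dd B$.
\item Our arguments are one-dimensional. We make no claim about higher dimensions, about pathwise uniqueness, or about deterministic starting points with $v=0$.
\end{enumerate}
\end{remark}

Next we identify the overdamped limit. Let $s(x)=\int_0^xe^{U}$. The diffusion with generator $e^U\partial_x(e^{-U}\partial_x)$ is the continuous process $Y$ for which $s(Y)$ is a local martingale with quadratic variation $2\int_0^\cdot e^{2U(Y_r)}\dd r$. By time change, its law is determined by that of $Y_0$.

\begin{theorem}\label{overdamped}
Let $U_n\geqslant-K(1+|x|)$ be continuous with $U_n\to U$ locally uniformly, and let $\gamma_n\to\infty$. Let $(X^n,V^n)$ be the energy solution with potential $U_n$, friction $\gamma_n$ and initial law $\nu\ll\Leb$. Then $(X^n_{\gamma_nt})_{t\geqslant0}$ converges in law in $C(\R_+;\R)$ to the diffusion with generator $e^U\partial_x(e^{-U}\partial_x)$, started from the first marginal of $\nu$.
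\end{theorem}

Our last theorem concerns long times at fixed friction. Following \cite{Bro86}, we call $a<b<c$ a \emph{valley} of a continuous function $w$ if $a<0<c$, $b\neq0$, and
\begin{enumerate}[(V1)]
\item $w(b)<w<w(a)$ on $(a,b)$ and $w(b)<w<w(c)$ on $(b,c)$;
\item $\min\{w(a),w(c)\}>w(b)+1$;
\item $\ell:=\max\{w(y)-w(x):x\in[a,c],\ y\text{ between }b\text{ and }x\}<1$.
\end{enumerate}

\begin{theorem}\label{local}
Let $w\in\cU_K$ with $w(0)=0$ have a valley $(a,b,c)$, and fix $\gamma>0$ and $\nu\ll\Leb$. Let $Z^h$ be the energy solution for the potential $U_h(x)=hw(x/h^2)$, and let $\pi_h$ be the probability measure with density proportional to $\1_{[ah^2,ch^2]}(x)e^{-U_h(x)-v^2/2}$. Then
\[
 \lim_{h\to\infty}\big\|\law(Z^h_{e^h})-\pi_h\big\|_{\mathrm{TV}}=0 .
\]
\end{theorem}

\begin{example}[Massive particle in a white noise force field]\label{ex}
Let $U=\sigma W$, where $\sigma>0$ and $W$ is a two-sided Brownian motion. Almost surely $U\geqslant-K(1+|x|)$ for some $K$. Theorem~\ref{main} constructs the quenched dynamics, measurably in $W$, and by Theorem~\ref{overdamped} its overdamped limit is Brox's diffusion, up to a constant time change.

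Recall that $x$ is an $h$-minimum of $U$ if it minimizes $U$ on an interval at both of whose ends $U\geqslant U(x)+h$, and that $h$-maxima are defined symmetrically. Let $a(h)<0<c(h)$ be the consecutive $h$-maxima around the origin and $b(h)$ the $h$-minimum between them. Almost surely $(a(1),b(1),c(1))$ is a valley of $U$, see \cite{Bro86,NP89}. Moreover, $hU(\cdot/h^2)$ has the law of $U$, and by (V1) we have $\pi_h(|x-bh^2|>\varepsilon h^2)\to0$ for every $\varepsilon>0$. Theorem~\ref{local} with $h=\log t$ thus gives the following.
\end{example}

\begin{corollary}
In Example~\ref{ex}, fix $\gamma>0$ and $\nu\ll\Leb$. As $t\to\infty$, the total variation distance between the quenched law of $(X_t,V_t)$ and the Gibbs measure conditioned on $x\in[a(\log t),c(\log t)]$ tends to zero in probability. Under the annealed law,
\[
 \frac{X_t-b(\log t)}{(\log t)^2}\to0\quad\text{in probability},\qquad \frac{X_t}{(\log t)^2}\to b(1)\quad\text{in law}.
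\]
\end{corollary}

The limit law, which was computed in \cite{Kes86}, is thus the same as without inertia.

\paragraph{Relation with \cite{GP24}.}
Gr\"afner and Perkowski show for additive non-degenerate noise that uniqueness of energy solutions can be reduced to a property of the generator: the image of the test functions under $\lambda-\cL$ should be dense in $H^{-1}$. We use this reduction in Section~\ref{sec:uni}. Their theorems need a drift that is, roughly, in $H^{-1}$ with respect to the noise. Here the noise acts only on $v$, so the corresponding space contains no distributions in $x$, and $\cL f$ does not belong to it even for $f\in C_c^\infty$. Both the test functions and the proof of density must therefore be different.

\paragraph{Plan of the paper.}
Section~\ref{sec:ex} constructs energy solutions and Section~\ref{sec:uni} proves Theorem~\ref{main}. Theorems~\ref{overdamped} and \ref{local} are proved in Section~\ref{sec:as}. Two elementary inequalities are deferred to the appendix.

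\paragraph{Notation.}
Let $\cN$ be the standard Gaussian measure on $\R$ and $\mu(\dd x,\dd v)=e^{-U(x)}\dd x\,\cN(\dd v)$, which may be an infinite measure. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$, and $\Pi f(x)=\int f(x,v)\cN(\dd v)$. The space $\cH^1$ has the norm $\|f\|_1^2=\|f\|^2+\|\partial_vf\|^2$, and its dual $\cH^{-1}\supset L^2(\mu)$ has the norm $\|\cdot\|_{-1}$. Gaussian integration by parts gives $\|vf\|\lesssim\|f\|_1$, where $\lesssim$ denotes inequality up to a constant. For smooth $U$ we set
\[
 \cA=v\partial_x-U'\partial_v,\qquad \cS=\partial_v^2-v\partial_v,\qquad \cL=\cA+\gamma\cS,\qquad\cL^*=-\cA+\gamma\cS ,
\]
and we note that
\begin{equation}\label{flux}
 e^{-U}\Pi(\cA f)=\partial_x\big(e^{-U}\Pi(vf)\big).
\end{equation}

\section{Existence of energy solutions}\label{sec:ex}

We start with two estimates for smooth potentials in which $U'$ plays no role.

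\begin{lemma}[Tightness]\label{tight}
Let $U_n\in\cU_K$ be smooth and locally uniformly convergent. Then the solutions of \eqref{SDE} do not explode, and their laws are tight in $C(\R_+;\R^2)$, uniformly in $n$ and in starting points from a compact set.
\end{lemma}

\begin{proof}
By \eqref{balance}, $\exp(E_t-E_0-\gamma t)$ is a positive local martingale up to the explosion time. Hence $\PP(\sup_t(E_t-E_0-\gamma t)>r)\leqslant e^{-r}$. Since $V_t^2\leqslant2E_t+2K(1+X_t^2)$ and $\dot X=V$, Gronwall's lemma excludes explosion and bounds $\sup_{t\leqslant T}|Z_t|$ in probability, uniformly. By \eqref{balance} the pair $(X,E)$ is then tight. The $U_n$ are locally equicontinuous, so $|V|=(2E-2U_n(X))^{1/2}$ is tight as well. As $V$ is continuous, its modulus of continuity is at most twice that of $|V|$.
\end{proof}

The next lemma is the forward--backward martingale argument of Lyons and Zheng \cite{LZ88}, in the form used in \cite{GJ13,GP24}. We regard $\cS$ as a self-adjoint operator on $L^2(\mu)$, with core $C_c^\infty(\R^2)$.

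\begin{lemma}[It\^o trick]\label{ito}
Let $U\in\cU_K$ be smooth. The $\sigma$-finite measure $\PP_\mu=\int\PP_z\,\mu(\dd z)$ is stationary. For $f$ in the domain of $\cS$ and $g\in L^2(\mu)$,
\begin{align}
 \EE_\mu\Big[\sup_{t\leqslant T}\Big|\int_0^t\cS f(Z_s)\,\dd s\Big|^2\Big]&\lesssim\frac T\gamma\|\partial_vf\|^2,\label{ito1}\\
 \EE_\mu\Big[\sup_{t\leqslant T}\Big|\int_0^tg(Z_s)\,\dd s\Big|^2\Big]&\lesssim\Big(T^2+\frac T\gamma\Big)\|g\|_{-1}^2,\label{ito2}
\end{align}
with absolute implicit constants.
\end{lemma}

\begin{proof}
If $U$ is quadratic and confining outside a compact set, it is classical that under $\PP_\mu$ the process $(X_{T-t},-V_{T-t})_{t\leqslant T}$ has the same law as $(Z_t)_{t\leqslant T}$. The restriction of $\PP_\mu$ to paths with $\sup_{t\leqslant T}|X_t|<R$ depends only on $U|_{[-R,R]}$. Letting $R\to\infty$ and using non-explosion, we obtain the same symmetry for our $U$. In particular $\mu$ is invariant, and $(Z_{T-t})_{t\leqslant T}$ has generator $\cL^*$.

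For $f\in C_c^\infty$, we add It\^o's formula for $Z$ to that for its time reversal and find
\begin{equation}\label{LZ}
 -2\gamma\int_0^t\cS f(Z_s)\,\dd s=M_t+\hat M_T-\hat M_{T-t}.
\end{equation}
Here $M$ and $\hat M$ are a forward and a backward martingale, whose brackets have density $2\gamma|\partial_vf|^2$ along the respective paths. Doob's inequality gives \eqref{ito1}, which extends to the domain of $\cS$. For \eqref{ito2} write $g=f-\cS f$, where $\|f\|_1=\|g\|_{-1}$.
\end{proof}

\begin{definition}[Energy solution]\label{def}
Let $U$ be continuous. A continuous adapted process $Z=(X,V)$ with $Z_0\sim\nu$ is an \emph{energy solution} to \eqref{SDE} if there are Borel sets $D_1\subset D_2\subset\dots$ with $\nu(\bigcup_kD_k)=1$, and constants $C_k$, $C_{k,T}$, such that:
\begin{enumerate}[i.]
\item $X$ and $E=H(X,V)$ satisfy \eqref{balance} for a Brownian motion $B$ in the same filtration $(\cF_t)$.
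\item (Incompressibility.) $\PP(Z_0\in D_k,\ Z_t\in\cdot)\leqslant C_k\,\mu$ for all $t\geqslant0$.
\item (Energy estimate.) For all $T>0$ and $g\in C_c(\R^2)$,
\[
 \EE\Big[\1_{D_k}(Z_0)\sup_{t\leqslant T}\Big|\int_0^tg(Z_s)\,\dd s\Big|^2\Big]\leqslant C_{k,T}\|g\|_{-1}^2 .
\]
\end{enumerate}
\end{definition}

\begin{proposition}[Existence]\label{exist}
Let $U_n\in\cU_K$ be smooth with $U_n\to U$ locally uniformly, and let $Z^n$ solve \eqref{SDE} with potential $U_n$ and initial law $\nu\ll\Leb$. Then $(Z^n)$ is tight and each limit point is an energy solution for $U$.
\end{proposition}

\begin{proof}
By Lemma~\ref{tight}, $(Z^n,B)$ is tight. Let $(Z,B)$ be a limit point. Then $B$ is a Brownian motion in the filtration of $(Z,B)$, and along the subsequence $\int V^n\dd B$ converges jointly in law to $\int V\dd B$, see \cite{KP91}. The Hamiltonians $H_n$ converge locally uniformly, so property i holds.

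Let $D_k=\{|x|\leqslant k,\ \dd\nu/\dd\mu\leqslant k\}$, and let $\mu_n$ be the measure associated with $U_n$. For large $n$ we have $\1_{D_k}\nu\leqslant2k\mu_n$. By Lemma~\ref{ito}, $Z^n$ satisfies ii and iii relative to $\mu_n$, with constants independent of $n$. For $g\in C_c(\R^2)$, both $\int g\,\dd\mu_n$ and the squared dual norm
\[
 \int e^{-U_n}\,\Pi\big(g(1-\cS)^{-1}g\big)\,\dd x
\]
converge to the corresponding expressions for $U$. The expectations converge too, because the initial law is fixed and $\1_{D_k}$ can be approximated in $L^1(\nu)$ by bounded continuous functions.
\end{proof}

Every $U\in\cU_K$ is a uniform limit of smooth elements of $\cU_{K+1}$, so energy solutions exist.

\section{Uniqueness and stability of energy solutions}\label{sec:uni}

\subsection{A core for the generator}

Let $U$ be continuous and $\Omega=\{(x,E):E>U(x)\}$. Our space of test functions $\cC$ consists of all
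\begin{equation}\label{test}
 f(x,v)=\varphi(x,H(x,v))+\sgn(v)\,\psi(x,H(x,v)),\qquad\varphi\in C_c^\infty(\R^2),\quad\psi\in C_c^\infty(\Omega).
\end{equation}
Such an $f$ is smooth in $v$, but in general no more regular in $x$ than $U$. We define
\[
 \cA f=v\,(\partial_x\varphi)(x,H)+|v|\,(\partial_x\psi)(x,H),\qquad \cL f=\cA f+\gamma\cS f,
\]
which for smooth $U$ agrees with the earlier definition. Both $f$ and $\cL f$ belong to $C_c(\R^2)$.

\begin{lemma}\label{mart}
If $Z$ is an energy solution and $f\in\cC$, then $f(Z_t)-\int_0^t\cL f(Z_s)\,\dd s$ is a martingale.
\end{lemma}

\begin{proof}
We have $\cS[\varphi(x,H)]=(1-v^2)\partial_E\varphi+v^2\partial_E^2\varphi$, so for the first term in \eqref{test} the claim is It\^o's formula for \eqref{balance}. The second term vanishes for $|v|\leqslant2\delta$, for some $\delta>0$. Consider the successive stochastic intervals that start when $|V|\geqslant\delta$ and end when $V=0$. Only finitely many meet a bounded time interval. On each of them $\sgn(V)$ is constant and we apply It\^o's formula to $\psi(X,E)$, while between them all terms vanish. The resulting local martingale is bounded on bounded time intervals.
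\end{proof}

Any $w\in\cH^1$ can be written as $w=w_+(x,H)+\sgn(v)w_-(x,H)$ with functions $w_\pm$ on $\Omega$, which we extend by zero to $\R^2$. For almost every $x$, the function $w_-(x,\cdot)$ is continuous and vanishes at $E=U(x)$. Since $\dd E=|v|\,\dd v$,
\begin{equation}\label{norm}
 \|w\|_1^2\simeq\sum_\pm\int e^{-U(x)}\,[w_\pm(x,U(x)+\cdot)]^2\,\dd x,\qquad [u]^2:=\int_0^\infty\big(r^{-1/2}u^2+r^{1/2}|u'|^2\big)e^{-r}\dd r ,
\end{equation}
where $\simeq$ means that the two sides are comparable. Let $(\cdot,\cdot)$ be the inner product of $\mathbb L=L^2(\R^2,e^{-E}\dd x\,\dd E)$. Then $\|w_\pm\|_{\mathbb L}^2\lesssim\int|v|w^2\dd\mu\lesssim\|w\|_1^2$, and for $f$ as in \eqref{test},
\begin{equation}\label{pairing}
 \langle\cA f,w\rangle=\sqrt{2/\pi}\,\big\{(\partial_x\varphi,w_-)+(\partial_x\psi,w_+)\big\}.
\end{equation}

\begin{proposition}\label{core}
Let $\lambda>0$. Then $\min\{\lambda,\gamma\}\|f\|_1\leqslant\|(\lambda-\cL)f\|_{-1}$ for all $f\in\cC$, and $(\lambda-\cL)\cC$ is dense in $\cH^{-1}$.
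\end{proposition}

\begin{proof}
By \eqref{pairing}, $\langle\cA f,f\rangle$ is a multiple of $\iint\partial_x(\varphi\psi)e^{-E}\dd x\,\dd E=0$. Hence $\langle(\lambda-\cL)f,f\rangle=\lambda\|f\|^2+\gamma\|\partial_vf\|^2$, which gives the inequality. For the density we must show that any $w\in\cH^1$ with
\begin{equation}\label{annih}
 \lambda\langle f,w\rangle+\gamma\langle\partial_vf,\partial_vw\rangle=\langle\cA f,w\rangle\qquad\text{for all }f\in\cC
\end{equation}
is zero.

\emph{Step 1: the test function.} Let $\rho$ be a smooth probability density supported in $(1,2)$, and $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$ for $\varepsilon\in(0,1)$. Define
\begin{equation}\label{J}
 J_\varepsilon u(E)=\int\rho_\varepsilon(s)u(E+s)\,\dd s,\qquad J_\varepsilon^*u(E)=\int\rho_\varepsilon(s)e^su(E-s)\,\dd s .
\end{equation}
Acting in the variable $E$, these operators are uniformly bounded on $\mathbb L$ and adjoint to each other. Let $M_\delta$ be the convolution in $x$, at fixed $E$, with an even mollifier supported in $[-\delta,\delta]$. Let $\zeta(x,E)=\zeta_0(x/R,E/R)$, where $\zeta_0\in C_c^\infty(\R^2)$ equals $1$ near the origin. Set
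\[
 \varphi=\zeta\,M_\delta J_\varepsilon(\zeta w_+),\qquad\psi=\zeta\,M_\delta J_\varepsilon^*(\zeta w_-).
\]
Both functions are in $C_c^\infty(\R^2)$. The function $J_\varepsilon^*(\zeta w_-)$ is supported in $\{E\geqslant U(x)+\varepsilon\}$. Since $U$ is locally uniformly continuous, $\psi$ is supported in $\Omega$ once $\delta$ is small, depending on $\varepsilon$ and $R$. Thus $(\varphi,\psi)$ defines some $f=f_{R,\varepsilon,\delta}\in\cC$.

\emph{Step 2: cancellation.} The adjoint of $\partial_xM_\delta J_\varepsilon$ in $\mathbb L$ is $-\partial_xM_\delta J_\varepsilon^*$, so
\[
 \big(\partial_xM_\delta J_\varepsilon(\zeta w_+),\zeta w_-\big)+\big(\partial_xM_\delta J^*_\varepsilon(\zeta w_-),\zeta w_+\big)=0 .
\]
In \eqref{pairing} there remain only the terms in which $\partial_x$ falls on the outer factor $\zeta$. Therefore
\begin{equation}\label{small}
 |\langle\cA f,w\rangle|\lesssim R^{-1}\|w_+\|_{\mathbb L}\|w_-\|_{\mathbb L}\lesssim R^{-1}\|w\|_1^2,
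\end{equation}
uniformly in $\varepsilon$ and $\delta$.

\emph{Step 3: convergence.} We claim that $f\to w$ in $\cH^1$ if we let $\delta\to0$, then $\varepsilon\to0$, and then $R\to\infty$. First, $|\partial_v[\zeta(x,H)]|\lesssim|v|/R$. So multiplication by $\zeta(x,H)$ is bounded on $\cH^1$, and $\zeta^2w\to w$ as $R\to\infty$.

For fixed $\varepsilon$, the functions $J_\varepsilon(\zeta w_+)$ and $J_\varepsilon^*(\zeta w_-)$ have compact support and lie in $L^2(\R_x;H^2(\R_E))$. Their mollifications $M_\delta$ converge in this space. They also converge in the norm \eqref{norm}, because $H^2(\R)\subset C_b^1(\R)$ and the weights $r^{\pm1/2}e^{-r}$ are integrable.

Finally, for fixed $x$, the operators \eqref{J} act on functions of $r=E-U(x)$ in a way that does not depend on $x$. Lemma~\ref{oneside} and dominated convergence in $x$ show that $J_\varepsilon(\zeta w_+)\to\zeta w_+$ and $J^*_\varepsilon(\zeta w_-)\to\zeta w_-$ in the norm \eqref{norm}. This proves the claim.

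Inserting $f$ in \eqref{annih} and using \eqref{small}, we obtain $\lambda\|w\|^2+\gamma\|\partial_vw\|^2=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of part i]
Let $g\in C_c(\R^2)$ and $\lambda>0$. By Proposition~\ref{core} there are $f_n\in\cC$ with $(\lambda-\cL)f_n\to g$ in $\cH^{-1}$, and $f_n$ converges in $\cH^1$ to some $u$. The function $u$ is chosen without reference to any solution.

Let $Z$ be an energy solution, let $s\geqslant0$, and let $\xi$ be a bounded $\cF_s$-measurable variable vanishing outside $\{Z_0\in D_k\}$. Put $p(t)=\EE[\xi u(Z_{s+t})]$ and $q(t)=\EE[\xi g(Z_{s+t})]$. We apply Lemma~\ref{mart} to $f_n$ and pass to the limit, using incompressibility for $f_n-u$ and the energy estimate for $(\lambda-\cL)f_n-g\in C_c(\R^2)$. The result is
\[
 p(t)=p(0)+\int_0^t(\lambda p(r)-q(r))\,\dd r .
\]
By incompressibility $p$ is bounded, and hence $p(0)=\int_0^\infty e^{-\lambda t}q(t)\,\dd t$. Since $\xi$ and $k$ are arbitrary,
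\begin{equation}\label{laplace}
 \EE\Big[\int_0^\infty e^{-\lambda t}g(Z_{s+t})\,\dd t\,\Big|\,\cF_s\Big]=u(Z_s).
\end{equation}
The right-hand side is well defined because $\law(Z_s)\ll\mu$.

Suppose that two energy solutions have the same joint law at times $0=t_0<\dots<t_j=s$, and let $\xi$ be a bounded function of the values at these times. By \eqref{laplace}, the continuous function $t\mapsto\EE[\xi g(Z_{s+t})]$ has the same Laplace transform for both solutions. By induction on $j$, the two laws agree. If $\xi$ is bounded and $\cF_s$-measurable with $\EE[\xi|Z_s]=0$, the same Laplace transform vanishes, which is the Markov property. Existence is Proposition~\ref{exist}. For smooth $U$ we may take $U_n=U$ there.
\end{proof}

\begin{proof}[Proof of part ii]
Suppose first that the $U_n$ are smooth. Let $\Phi$ be a bounded Lipschitz functional on $C([0,T];\R^2)$ and $\phi_n(z)=\EE^{U_n}_z[\Phi]$. By part i and Proposition~\ref{exist}, $\int\phi_n\dd\nu$ converges for each $\nu\ll\Leb$ to the expectation of $\Phi$ under the energy solution. We show that $(\phi_n)$ is equicontinuous at each $z_0=(x_0,v_0)$ with $v_0\neq0$. By symmetry let $v_0>0$.

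For small $r$, uniformly in $n$, we have $v\in[v_0/2,2v_0]$ on
\[
 Q_n=\{v>0,\ |x-x_0|<r^2,\ |H_n(x,v)-H_n(z_0)|<r\},
\]
and these sets contain a fixed neighbourhood of $z_0$. The exit time $\tau$ from $Q_n$ is at most $4r^2/v_0$. Let
\[
 \tilde\phi_n(z)=\EE_z^{U_n}[\phi_n(Z_\tau)]=\EE_z^{U_n}[\Phi(Z_{\tau+\cdot})].
\]
By Lemma~\ref{tight}, $\sup_n\sup_{Q_n}|\phi_n-\tilde\phi_n|\to0$ as $r\to0$. The function $\tilde\phi_n$ is bounded by $\|\Phi\|_\infty$ and is harmonic for the diffusion in $Q_n$. In the variables $(x,E)$ it therefore solves
\[
 \partial_x\tilde\phi_n+\gamma v\,\partial_E^2\tilde\phi_n+\gamma(v^{-1}-v)\,\partial_E\tilde\phi_n=0,\qquad v=\sqrt{2(E-U_n(x))}.
\]
This is a parabolic equation with time variable $-x$, whose coefficients are bounded and elliptic uniformly in $n$. Bounded solutions of such equations satisfy interior H\"older estimates that depend only on these bounds \cite{KS80}. As the $H_n$ are locally equicontinuous, $(\tilde\phi_n)$ is equicontinuous at $z_0$ for each fixed $r$, and hence so is $(\phi_n)$.

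It follows that $\phi_n$ converges locally uniformly on $\{v\neq0\}$ to a continuous limit, which is determined by its integrals against all $\nu\ll\Leb$. Together with tightness, this defines $\PP^U_z$ and proves the claim for smooth $U_n$. In general, choose smooth $\tilde U_n$ with $\|\tilde U_n-U_n\|_\infty\leqslant1/n$ such that $\PP_z^{\tilde U_n}$ is within Prokhorov distance $1/n$ of $\PP_z^{U_n}$, and apply the smooth case to $(\tilde U_n)$.
\end{proof}

\section{Asymptotics of energy solutions}\label{sec:as}

\subsection{The overdamped limit}

The usual proof of the overdamped limit corrects a test function $F(x)$ by $\gamma^{-1}vF'(x)$, and applying $\cA$ to this corrector produces $U'$. We replace it by a nearby smooth function of $(x,E)$ and control the error with \eqref{ito1}.

\begin{proof}[Proof of Theorem~\ref{overdamped}]
By Theorem~\ref{main} and a diagonal argument we may assume that the $U_n$ are smooth. By approximation in total variation we may assume that $\nu$ has a bounded density with compact support. Then $\nu\leqslant C\mu_n$ for all $n$. Let $Y^n_t=X^n_{\gamma_nt}$.

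\emph{Tightness.} We argue as in \cite{Tak89}. For large $R$, modify $U_n$ outside $[-R,R]$ to a smooth confining potential such that $\mu_n$ has total mass at most $e^{CR}$. Under the corresponding stationary probability measure, \eqref{LZ} with $f=v$ reads
\[
 Y^n_t-Y^n_0=2^{-1/2}(\beta_t+\hat\beta_T-\hat\beta_{T-t}),\qquad t\leqslant T,
\]
for two standard Brownian motions $\beta,\hat\beta$. Up to its exit from $[-R,R]$, the law of the original process is at most $Ce^{CR}$ times the stationary law. Its exit probability before time $T$ is thus $\lesssim e^{CR-cR^2/T}$, uniformly in $n$. For fixed $R$ the same comparison controls the modulus of continuity. So $(Y^n)$ is tight.

\emph{Identification.} Let $q\in C_c^1(\R)$ and let $F$ be a primitive of $e^Uq$. Choose a smooth $\tilde U$ with $\tilde U>U$ on the support of $q$, and $\kappa\in C_c^\infty((0,\infty))$ with $\int|v|\kappa(v^2/2)\,\cN(\dd v)=1$. Set
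\[
 k_n(x,v)=\sgn(v)\,q(x)\,e^{\tilde U(x)}\,\kappa\big(H_n(x,v)-\tilde U(x)\big).
\]
For large $n$ we have $U_n\leqslant\tilde U$ on the support of $q$. Then $k_n$ and $\cA_nk_n$ are bounded and compactly supported, uniformly in $n$. The substitution $E=H_n$ gives $e^{-U_n}\Pi(vk_n)=q$, so that $\Pi\cA_nk_n=e^{U_n}q'$ by \eqref{flux}. Since $\cS v=-v$,
\[
 \cL_n\big(F+\gamma_n^{-1}k_n\big)=\gamma_n^{-1}e^{U_n}q'+\cS(k_n-vF')+\gamma_n^{-1}(1-\Pi)\cA_nk_n .
\]
By the Gaussian Poincar\'e inequality, $(1-\Pi)\cA_nk_n=\cS g_n$ with $\|\partial_vg_n\|\leqslant\|\cA_nk_n\|$, the norms being taken in $L^2(\mu_n)$. We apply \eqref{ito1} with time horizon $\gamma_nT$. It shows that on $[0,T]$ the process
\[
 F(Y^n_t)-\int_0^t(e^Uq')(Y_r^n)\,\dd r
\]
differs from a martingale by an error whose $L^2(\PP)$-norm is at most $C\|\partial_v(k_n-vF')\|+o(1)$.

Odd functions in $C_c^\infty(\R\setminus\{0\})$ are dense among the odd functions in $H^1(\cN)$. We may therefore choose $\kappa$ such that $\sgn(v)\kappa(v^2/2)$ is close to $v$ in $H^1(\cN)$, and then $\tilde U$ uniformly close to $U$. This makes $\limsup_n\|\partial_v(k_n-vF')\|$ arbitrarily small. Hence $F(Y_t)-\int_0^t(e^Uq')(Y_r)\,\dd r$ is a martingale for every limit point $Y$. Taking $q=1$ and $q=2s$ on large intervals, we find that $s(Y)$ and $s(Y)^2-2\int_0^\cdot e^{2U(Y_r)}\dd r$ are local martingales.
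\end{proof}

\subsection{Localization}

Call a potential \emph{regular} if it is smooth and equals $|x|$ plus a constant near each of $\pm\infty$. For such $U$ and $f_0\in C_b^\infty$, the solution of $\partial_tf=\cL^*f$ has bounded derivatives in $(x,v)$, locally uniformly in time, which justifies the integrations by parts below. Let $\omega\geqslant1$ be such that $|U(x)-U(y)|\leqslant\omega$ whenever $|x-y|\leqslant1$. For $f\in\cH^1$ we write
\[
 m_f=\Pi f,\qquad D_f=\big(\Pi|\partial_vf|^2\big)^{1/2},
\]
so that $\Pi(f-m_f)^2\leqslant D_f^2$ by the Gaussian Poincar\'e inequality.

To transfer information from $v$ to $x$, we use test functions that live at energies above the local oscillations of $U$. Let $\bar U=U*\eta+\omega$, where $\eta$ is a fixed mollifier supported in $[-1,1]$. Then $U\leqslant\bar U\leqslant U+2\omega$ and $|\bar U'|\lesssim\omega$. Fix $\chi\in C_c^\infty((1,2))$ with $\int\chi=\sqrt{\pi/2}$, and for locally Lipschitz $q$ set
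\[
 O_q(x,v)=\sgn(v)\,q(x)\,e^{H}\chi(H-\bar U(x)).
\]

\begin{lemma}\label{odd}
There is $\Lambda\leqslant e^{C\omega}$, with $C$ absolute, such that
\begin{gather*}
 |\langle O_q,f\rangle|\leqslant\Lambda\int|q|\min\big\{D_f,(\Pi f^2)^{1/2}\big\}\,\dd x,\qquad|\langle\partial_vO_q,\partial_vf\rangle|\leqslant\Lambda\int|q|D_f\,\dd x,\\
 \Big|\langle\cA O_q,f\rangle-\int q'm_f\,\dd x\Big|\leqslant\Lambda\int(|q|+|q'|)D_f\,\dd x .
\end{gather*}
\end{lemma}

\begin{proof}
We have $e^{-U}O_q=q\theta_0$ and, since $\cA H=0$, also $e^{-U}\cA O_q=q'\theta_1-q\theta_2$, where
\[
 \theta_0=\sgn(v)e^{v^2/2}\chi(H-\bar U),\qquad\theta_1=v\theta_0,\qquad\theta_2=\bar U'|v|e^{v^2/2}\chi'(H-\bar U).
\]
These functions are supported in $\{1<v^2/2<2+2\omega\}$, so they and $\partial_v\theta_0$ are bounded by $e^{C\omega}$. By oddness $\Pi\theta_0=0$. As $\bar U\geqslant U$, the substitution $E=H$ gives $\Pi\theta_1=\sqrt{2/\pi}\int\chi=1$ and $\Pi\theta_2=0$. It remains to write $f=m_f+(f-m_f)$ and to apply the Cauchy--Schwarz inequality in $v$.
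\end{proof}

For a point $x_*\in\R$ let
\begin{equation}\label{B}
 \mathsf B=\max\Big\{\sup_{x>x_*}\int_x^\infty e^{-U}\int_{x_*}^xe^U,\ \sup_{x<x_*}\int_{-\infty}^xe^{-U}\int_x^{x_*}e^U\Big\}.
\end{equation}
The next estimate follows the modified-norm scheme of Dolbeault, Mouhot and Schmeiser \cite{DMS15}. With $O_q$ as the auxiliary function, no bound on $U'$ or $U''$ enters.

\begin{proposition}[Relaxation]\label{relax}
Let $U$ be regular, and let $f_t$ solve $\partial_tf=\cL^*f$ with $f_0\in C_b^\infty$ and $\int f_0\,\dd\mu=0$. Then
\[
 \|f_t\|^2\leqslant3e^{-t/(3\Theta)}\|f_0\|^2,\qquad\Theta=C_\gamma e^{C\omega}(1+\mathsf B).
\]
\end{proposition}

\begin{proof}
Let $m=m_{f_t}$, $q_t(x)=\int_{-\infty}^xme^{-U}$ and $G(t)=\langle O_{q_t},f_t\rangle$. By Lemma~\ref{hardy}, $\int q_t^2e^U\leqslant4\mathsf B\|m\|^2$, and so $|G|\leqslant2\Lambda\sqrt{\mathsf B}\,\|f\|^2$. By \eqref{flux}, $|\partial_tq|=e^{-U}|\Pi(vf)|\leqslant e^{-U}D_f$. Also $\int q'm\,\dd x=\|m\|^2$. Lemma~\ref{odd} gives
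\begin{align*}
 G'&=\langle\cA O_q,f\rangle-\gamma\langle\partial_vO_q,\partial_vf\rangle+\langle O_{\partial_tq},f\rangle\\
 &\geqslant\|m\|^2-(1+\gamma)\Lambda(1+2\sqrt{\mathsf B})\|m\|\|\partial_vf\|-\Lambda\|\partial_vf\|^2 .
\end{align*}
Since $\|f\|^2\leqslant\|m\|^2+\|\partial_vf\|^2$, we can choose $\Theta$ of the stated form such that
\[
 G'\geqslant\tfrac12\|f\|^2-2\gamma\Theta\|\partial_vf\|^2,\qquad|G|\leqslant\tfrac12\Theta\|f\|^2 .
\]
Now $\partial_t\|f\|^2=-2\gamma\|\partial_vf\|^2$. Thus $\Psi=\Theta\|f\|^2-G$ satisfies $\Psi'\leqslant-\frac12\|f\|^2\leqslant-\Psi/(3\Theta)$, and the claim follows.
\end{proof}

We turn to the setting of Theorem~\ref{local}. After reflecting $(x,v)\mapsto(-x,-v)$ if necessary, we have $b>0$. Write $(a_h,b_h,c_h)=h^2(a,b,c)$. Let $\tilde U_h$ be the continuous function which equals $U_h$ on $[a_h,c_h]$, has slope $-1$ to the left of $a_h$, and has slope $1$ to the right of $c_h$.

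Below, $U$ is any regular potential with $\|U-\tilde U_h\|_\infty\leqslant1$. We write $\alpha\preceq\alpha'$ if $\alpha\leqslant e^{o(h)}\alpha'$ as $h\to\infty$, uniformly over such $U$. Since $w$ is uniformly continuous on $[a,c]$, we may take $\omega=o(h)$, so that $\Lambda\preceq1$.

\begin{proposition}[Confinement]\label{confine}
Let $\nu$ have a density in $C_c^\infty(\R^2)$. There is $\delta>0$ such that the solution of \eqref{SDE} with potential $U$ satisfies
\[
 \PP\big(X_t\notin(a_h,c_h)\text{ for some }t\leqslant e^h\big)\preceq e^{-\delta h}.
\]
\end{proposition}

\begin{proof}
Choose an integer $k$ and a smooth function $f_0=f_0(x)\in[0,1]$, supported in $[-k,k]$ and equal to $1$ on the support of $\nu$. As $w(0)=0$, we have $|U|=o(h)$ on $[-k,k]$. Hence $\dd\nu/\dd\mu\preceq f_0$ and $\int f_0\,\dd\mu\preceq1$. Let $\lambda=e^{-h}$, let $f_t$ solve $\partial_tf=\cL^*f$, and put
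\[
 u=\int_0^\infty e^{-\lambda t}f_t\,\dd t\geqslant0,\qquad\text{so that}\qquad(\lambda+\cA-\gamma\cS)u=f_0 .
\]
The identities below are justified by truncating the time integral at $N$. This changes the right-hand side uniformly by $O(e^{-\lambda N})$, and the truncations converge to $u$ uniformly and in $\cH^1$.

Write $m=m_u$, $D=D_u$ and $\bar m(y)=\int_y^{y+1}m$. Testing the equation with $1$ and with $u$ gives
\begin{equation}\label{basic}
 \int me^{-U}\dd x\preceq e^h,\qquad\gamma\int D^2e^{-U}\dd x\leqslant Q:=\langle u,f_0\rangle .
\end{equation}
With $w_0:=w(b)+1$, the first bound implies $\bar m(b_h)\preceq e^{hw_0}$.

To leave $(a_h,c_h)$, the process must cross $[y,y+1]$ for $y=a_h$ or $y=c_h-1$. Such a crossing before time $e^h$ forces $\int_0^{e^h}|V_t|\1_{[y,y+1]}(X_t)\,\dd t\geqslant1$. Since $\Pi(|v|u)\leqslant m+D$, Markov's inequality bounds its probability by $e^{o(h)}I(y)$, where
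\[
 I(y):=\int_y^{y+1}(m+D)e^{-U}\dd x .
\]

\emph{Step 1: comparison of local averages.} For $y<z$, test the equation with $O_q$, where $q$ is the compactly supported primitive of $\1_{[y,y+1]}-\1_{[z,z+1]}$. By parity $\langle O_q,f_0\rangle=0$, so
\[
 \langle\cA O_q,u\rangle=\lambda\langle O_q,u\rangle+\gamma\langle\partial_vO_q,\partial_vu\rangle .
\]
Lemma~\ref{odd} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{compare}
 |\bar m(y)-\bar m(z)|\preceq\Big(\int_y^{z+1}e^U\Big)^{1/2}\Big(\int_y^{z+1}D^2e^{-U}\Big)^{1/2}.
\end{equation}

\emph{Step 2: the left wall.} Let $w_1=\max\{w_0,\max_{[0,b]}w\}$. By (V1) and (V2), $w_1<w(a)$. From \eqref{basic} and \eqref{compare} with $z=b_h$,
\[
 Q\preceq\sum_{y=-k}^{k-1}\bar m(y)\preceq e^{hw_0}+e^{hw_1/2}Q^{1/2},
\]
and therefore $Q\preceq e^{hw_1}$. Another application of \eqref{compare} gives $\bar m(a_h)\preceq e^{h(w(a)+w_1)/2}$. Consequently,
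\[
 I(a_h)\preceq e^{-hw(a)}\bar m(a_h)+e^{-hw(a)/2}Q^{1/2}\preceq e^{-h(w(a)-w_1)/2}.
\]

\emph{Step 3: the right wall.} It may happen that $w_1>w(c)$, so we need a better bound on the dissipation to the right of $b_h$. Let $\cE(x)=\gamma\int_x^\infty D^2e^{-U}$ and $j=e^{-U}\Pi(vu)$. For $x\geqslant k$ we integrate the equation against $1$ and against $u$ over $(x,\infty)\times\R$. By \eqref{flux},
\[
 0\leqslant j(x)=\lambda\int_x^\infty me^{-U}\preceq1,\qquad\cE(x)\leqslant\tfrac12e^{-U(x)}\Pi(vu^2)(x).
\]
Gaussian integration by parts gives
\[
 \tfrac12\Pi(vu^2)=m\,\Pi(vu)+\Pi\big((u-m)\partial_vu\big)\leqslant m\,\Pi(vu)+D^2 .
\]
Thus $\cE\leqslant mj-\gamma^{-1}\cE'$, that is, $(e^{\gamma x}\cE)'\leqslant\gamma e^{\gamma x}mj$ almost everywhere on $[k,\infty)$. We integrate over $[b_h-h^{3/2},b_h]$. For large $h$ this interval lies to the right of $k$, and on it $U=hw(b)+o(h)$. With \eqref{basic} we get
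\[
 \cE(b_h)\preceq e^{-\gamma h^{3/2}}Q+\int_{b_h-h^{3/2}}^{b_h}m\preceq e^{hw_0}.
\]
Now \eqref{compare} with $y=b_h$ and $z=c_h-1$ gives $\bar m(c_h-1)\preceq e^{h(w(c)+w_0)/2}$. Hence
\[
 I(c_h-1)\preceq e^{-hw(c)}\bar m(c_h-1)+e^{-hw(c)/2}\cE(b_h)^{1/2}\preceq e^{-h(w(c)-w_0)/2},
\]
and $w(c)>w_0$ by (V2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By Theorem~\ref{main}.ii and approximation in total variation, we may assume that $\nu$ has a density in $C_c^\infty(\R^2)$. Let $U$ be as above and take $x_*=b_h$ in \eqref{B}. Pairs of points in $[a_h,c_h]$ are controlled by (V3). The linear parts contribute $O(h^2)$, because by (V1) the maximum of $\tilde U_h$ on each half of the valley is attained at its outer end. Hence $\mathsf B\preceq e^{h\ell}$.

Apply Proposition~\ref{relax} to $f_0=\dd\nu/\dd\mu-1/\mu(\R^2)$, for which $\mu(\R^2)^{1/2}\|f_0\|\leqslant e^{Ch}$. At time $e^h$, the law of the solution with potential $U$ is then within total variation distance
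\[
 e^{Ch}\exp\big(-e^{(1-\ell)h-o(h)}\big)
\]
of $\mu/\mu(\R^2)$.

Now fix $h$. Choose smooth $U^n\to U_h$ and regular $\tilde U^n\to\tilde U_h$, both uniformly, with $U^n=\tilde U^n$ on $[a_h,c_h]$. The two classical solutions, driven by the same noise, coincide until they leave $(a_h,c_h)$. By the last bound and Proposition~\ref{confine}, the law at time $e^h$ of the solution for $U^n$ is within $\varepsilon_h$ of the normalized Gibbs measure of $\tilde U^n$. Here $\varepsilon_h\to0$, and $\varepsilon_h$ does not depend on $n$.

We let $n\to\infty$, using Theorem~\ref{main} and the lower semicontinuity of total variation under weak convergence. It follows that $\law(Z^h_{e^h})$ is within $\varepsilon_h$ of the normalized Gibbs measure of $\tilde U_h$. By (V2), that measure gives mass $\preceq e^{-h}$ to $\{x\notin[a_h,c_h]\}$, and its conditioning on the complement is $\pi_h$.
\end{proof}

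\appendix
\section{Auxiliary results}

\begin{lemma}[One-sided mollifiers]\label{oneside}
Let $u$ be a function on $(0,\infty)$ with $[u]<\infty$, where $[\cdot]$ is the norm in \eqref{norm}, and extend it by zero. Then $[J_\varepsilon u]\lesssim[u]$ uniformly in $\varepsilon\in(0,1)$, and $[J_\varepsilon u-u]\to0$ as $\varepsilon\to0$. If $u(0+)=0$, the same holds for $J_\varepsilon^*$.
\end{lemma}

\begin{proof}
Note that $u'$ is integrable near $0$. On $(0,\infty)$ we have $(J_\varepsilon u)'=J_\varepsilon u'$, and also $(J_\varepsilon^*u)'=J_\varepsilon^*u'$ if $u(0+)=0$. It is therefore enough to show that both families are uniformly bounded, and converge strongly to the identity, on $L_\sigma=L^2((0,\infty),r^\sigma e^{-r}\dd r)$ for $\sigma=\pm\frac12$.

We have $|J_\varepsilon u(r)|^2\lesssim\varepsilon^{-1}\int_{r+\varepsilon}^{r+2\varepsilon}u^2$, so
\[
 \|J_\varepsilon u\|^2_{L_\sigma}\lesssim\int_\varepsilon^\infty u(y)^2\Big(\frac1\varepsilon\int_{(y-2\varepsilon)_+}^{y-\varepsilon}r^\sigma\dd r\Big)e^{-y}\dd y .
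\]
The bracket is $\lesssim y^\sigma$: for $y\geqslant3\varepsilon$ because $y/3\leqslant r\leqslant y$, and for $\varepsilon<y<3\varepsilon$ because $\sigma>-1$. The bound for $J_\varepsilon^*$ follows, since $L_\sigma$ and $L_{-\sigma}$ are dual under the pairing $\int u\tilde u\,e^{-r}\dd r$. Strong convergence is clear on the dense subspace $C_c((0,\infty))$.
\end{proof}

\begin{lemma}\label{hardy}
Let $U$ be regular, let $m$ be bounded with $\int me^{-U}=0$, and let $q(x)=\int_{-\infty}^xme^{-U}$. Then $\int q^2e^U\leqslant4\mathsf B\int m^2e^{-U}$.
\end{lemma}

\begin{proof}
Muckenhoupt's inequality \cite{Muc72} states that $\int\phi^2e^{-U}\leqslant4\mathsf B\int|\phi'|^2e^{-U}$ for absolutely continuous $\phi$ with $\phi(x_*)=0$. Take $\phi'=qe^U\1_{[-n,n]}$. Since $q$ vanishes at $\pm\infty$,
\[
 \int_{-n}^nq^2e^U=-\int\phi\,me^{-U}\leqslant\Big(4\mathsf B\int_{-n}^nq^2e^U\Big)^{1/2}\Big(\int m^2e^{-U}\Big)^{1/2}.
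\]
Now let $n\to\infty$.
\end{proof}

\end{document}
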